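\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{\textit{Q.E.D.}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathfrak H}
\newcommand{\ve}{\varepsilon}
\newcommand{\met}{\mathbf g}

\title{Cusp forms without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known constructions of Maass cusp forms with eigenvalue above $1/4$ rely on arithmetic or on a symmetry of the surface. Computations of Farmer and Lemurell indicated that neither is necessary, and we prove this. For example, given $g\ge2$, $n\ge1$ and $\lambda>1/4$, some hyperbolic surface of genus $g$ with $n$ cusps has a cusp form of eigenvalue $\lambda$, although its fundamental group is non-arithmetic and lies in no larger discrete group of isometries. In large genus, any finite set of such eigenvalues can be prescribed. We also show that these surfaces fill out a set of at least the dimension predicted by counting parameters. We do not determine the rest of their cuspidal spectrum.
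\end{abstract}

\noindent 1. Introduction\\
2. Pseudo-Laplacians in families\\
\hspace*{1.5em}2.1 Pseudo-Laplacians and cusp forms\\
\hspace*{1.5em}2.2 A Borsuk--Ulam lemma with parameters\\
\hspace*{1.5em}2.3 Breaking a reflection\\
3. Eigenfunctions on pinched surfaces\\
\hspace*{1.5em}3.1 Constant terms in collars\\
\hspace*{1.5em}3.2 Constant terms on the thrice-punctured sphere\\
\hspace*{1.5em}3.3 Limits of eigenfunctions\\
4. Symmetric surfaces and their twists\\
\hspace*{1.5em}4.1 The surfaces $Y(\ell,\tau)$\\
\hspace*{1.5em}4.2 Absence of symmetry for $\tau\ne0$\\
\hspace*{1.5em}4.3 Counting odd eigenvalues for $\tau=0$\\
\hspace*{1.5em}4.4 Detecting eigenfunctions for $\tau=0$\\
5. Cusp forms on asymmetric surfaces\\
\hspace*{1.5em}5.1 Prescribed eigenvalues\\
\hspace*{1.5em}5.2 Dimension of the set of examples\\
\hspace*{1.5em}5.3 Remarks on what is not proved

\section{Introduction}

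The smallest case of Theorem \ref{main} already shows the phenomenon. There is a hyperbolic surface $\Gamma\backslash\HH$ of genus $2$, with one cusp, which has a cusp form of eigenvalue exactly $1$, and for which $\Gamma$ is its own commensurator in the full isometry group of the upper half-plane $\HH$. We call a surface with the latter property \emph{asymmetric}. An asymmetric surface is not arithmetic and has no non-trivial Hecke correspondences. It has no isometry other than the identity, of either orientation, and it covers no smaller orbifold.

On a non-compact surface of finite area the continuous spectrum is $[\frac14,\infty)$, and a square-integrable eigenfunction with eigenvalue $\lambda>\frac14$ must have vanishing constant term at every cusp. This is an overdetermined problem, and two sources of solutions are classical. For congruence groups, Selberg obtained an abundance of cusp forms from the trace formula. For surfaces with a symmetry, or with a covering map onto a smaller orbifold, an invariant space of functions may miss the continuous spectrum altogether. Thus, if a reflection fixes every cusp, all odd eigenfunctions in $L^2$ are cusp forms. See \cite{Str} for this mechanism on noncongruence groups.

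Most later work explains why other solutions should be scarce. Colin de Verdi\`ere \cite{CdV} showed that a generic compactly supported change of the metric removes all embedded eigenvalues. Phillips and Sarnak \cite{PS} gave a criterion for a cusp form to dissolve along a curve in Teichm\"uller space, which led to the conjecture that a generic surface has at most finitely many. Wolpert \cite{W2} and Luo \cite{Luo} proved results in this direction under hypotheses on multiplicities, and Hillairet and Judge \cite{HJ} proved the analogue for triangles with a cusp.

In that setting the computations of Farmer and Lemurell \cite{FL} were a surprise. In several Teichm\"uller spaces of groups with one cusp, they followed apparent cusp forms along hypersurfaces, through groups which are neither arithmetic nor symmetric. Avelin \cite{Av} and Levitin and Strohmaier \cite{LS} carried out related computations of resonances. As \cite{FL} points out, a floating-point calculation cannot tell a vanishing constant term from a very small one. This left open whether any asymmetric surface has an embedded eigenvalue, and we know of no earlier proof that one does.

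Theorem \ref{main} answers the question. Any one eigenvalue $\lambda>\frac14$ occurs on an asymmetric surface of each type $(g,n)$ with $g\ge2$ and $n\ge1$. Any finite set of such eigenvalues occurs once $g$ is large. Theorem \ref{dim} shows that, when $kn<3g-3+n$, the asymmetric surfaces with at least $k$ embedded eigenvalues form a set of dimension at least
\[
(6g-6+2n)-kn .
\]
For $k=n=1$ this is the dimension of a hypersurface, as the count in \cite{FL} predicts. All this is compatible with the Phillips--Sarnak conjecture: it bounds the exceptional set from below.

The proof uses the pseudo-Laplacian of Lax--Phillips \cite{LP} and Colin de Verdi\`ere \cite{CdV}, whose spectrum is discrete and moves continuously with the metric. An eigenfunction of it is a cusp form when $n$ real numbers vanish. Start from a surface with a reflection, and twist along $3g-3+n$ closed geodesics. For an eigenfunction which was odd, those $n$ numbers are odd functions of the twist. When $g\ge2$, the Borsuk--Ulam theorem makes them vanish somewhere on every small sphere of twists. No derivative is computed, so no non-vanishing theorem for $L$-functions is needed.

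Tuning parameters to keep an eigenvalue embedded is a familiar idea in other scattering problems. See Friedrich and Wintgen \cite{FW}, Nazarov \cite{Naz}, and, for an argument by mapping degree, Lu and Zhou \cite{LZ}. Prescribing eigenvalues by a stable argument near a degenerate metric goes back to \cite{CdV2}, where the curvature is allowed to vary.

Constant curvature brings two difficulties. Our surfaces degenerate to thrice-punctured spheres, and the prescribed $\lambda$ might be a cuspidal eigenvalue of $\Gamma(2)$, of unknown multiplicity. Proposition \ref{limit} deals with this by the Schwarz lemma. Further, a length which tunes one eigenvalue may also tune another, so we cannot adjust eigenvalues one at a time. We adjust their counting functions instead, and these are linearly independent by Lemma \ref{span}.

\section{Pseudo-Laplacians in families}

Eigenfunctions are real-valued. They satisfy $-\Delta u=\lambda u$, where $\Delta=y^2(\partial_x^2+\partial_y^2)$, and we always write
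\[
\lambda=\tfrac14+r^2,\qquad s=\tfrac12+ir,\qquad r>0 .
\]

\subsection{Pseudo-Laplacians and cusp forms}

Let $X$ be a hyperbolic surface of finite area with $n$ cusps, each with the usual coordinates $x\in\R/\Z$, $y\ge1$. The constant term of $u$ in a cusp is $\int_0^1u(x,y)\,dx$. Fix $a>1$, and let $V$ be the space of real $u\in H^1(X)$ whose constant terms all vanish for $y\ge a$. The inclusion $V\to L^2(X)$ is compact \cite{LP,CdV}. The \emph{pseudo-Laplacian} is the self-adjoint operator defined by the Dirichlet integral on $V$. Its $\lambda$-eigenspace is the kernel of the form
\[
Q(u,v)=\int_X(\nabla u\cdot\nabla v-\lambda uv)\,dA\qquad(u,v\in V).
\]

An element $u$ of this kernel satisfies $-\Delta u=\lambda u$, except that the derivatives of its constant terms may jump at $y=a$. On $1\le y\le a$, each constant term is a multiple of $\sqrt y\,\sin(r\log(y/a))$. Choose $a'\in(1,a)$ with $r\log(a/a')<\pi$, and let $\eta:V\to\R^n$ evaluate the constant terms at height $a'$. Then \emph{an element $u$ of the kernel is a cusp form if and only if $\eta u=0$}.

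\subsection{A Borsuk--Ulam lemma with parameters}

Let $K=[-1,1]^k$. The following combines the theorems of Poincar\'e--Miranda and Borsuk--Ulam.

\begin{lem}\label{BU}
Let $S^d$ be a sphere about the origin of $\R^{d+1}$. Let $f:K\times S^d\to\R^k$ and $c:K\times S^d\to\R^d$ be continuous, with
\[
f(t,-\tau)=f(t,\tau),\qquad c(t,-\tau)=-c(t,\tau).
\]
If $t_if_i(t,\tau)<0$ whenever $|t_i|=1$, then $f$ and $c$ have a common zero.
\end{lem}

\begin{proof}
The pair $(f,c)$ is a section of a vector bundle over $K\times\R P^d$, namely the sum of $k$ trivial and $d$ tautological line bundles. The linear homotopy from it to the section $(-t,\tau_1,\dots,\tau_d)$ has no zero on the boundary. The latter section has exactly one zero, which is transversal. The number of zeros modulo $2$ is invariant under such homotopies, so $(f,c)$ vanishes somewhere.
\end{proof}

\subsection{Breaking a reflection}\label{families}

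Fix a smooth surface with $n$ cusps, and an involution $\sigma$ acting in each cusp by $x\to-x$. Let $\met_{t,\tau}$ be hyperbolic metrics on it, depending continuously on $t\in K$ and on $\tau$ near $0$ in $\R^D$. Assume that they are all the standard metric in the cusps, and that
\begin{equation}\label{equiv}
\sigma^*\met_{t,\tau}=\met_{t,-\tau}.
\end{equation}
The space $V$ does not depend on the parameters, and splits into odd and even parts $V^-\oplus V^+$. Odd functions have zero constant terms, so $\eta V^-=0$. For $\tau=0$ the involution is an isometry. Let $\mu_1(t)\le\mu_2(t)\le\cdots$ be the eigenvalues of $\met_{t,0}$ on odd functions.

\begin{thm}\label{break}
Let $\lambda_1,\dots,\lambda_k:K\to(\frac14,\infty)$ be continuous. Suppose that, for each $i$:
\begin{itemize}
\item[(a)] there is an index $j$ such that $t_i\,(\mu_j(t)-\lambda_i(t))<0$ whenever $|t_i|=1$;
\item[(b)] there are bounded linear maps $\Pi_t^-:V^-\to\R^p$ and $\Pi_t^+:V^+\to\R^q$, norm-continuous in $t$, which are injective on the odd and the even $\lambda_i(t)$-eigenspaces, respectively, of the pseudo-Laplacian of $\met_{t,0}$.
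\end{itemize}
Suppose that $d=kp(q+n)$ is less than $D$. Then for all sufficiently small $\ve>0$, every $(d+1)$-dimensional subspace of $\R^D$ contains a vector $\tau$ with $|\tau|=\ve$ such that, for some $t\in K$, the metric $\met_{t,\tau}$ has cusp forms with all the eigenvalues $\lambda_1(t),\dots,\lambda_k(t)$.
\end{thm}

\begin{proof}
Choose one height $a'$ suitable for all the $\lambda_i(t)$, and fix $i$. Give $V$ a fixed $\sigma$-invariant inner product. The form $Q$ for $\met_{t,\tau}$ and $\lambda_i(t)$ is represented by a bounded self-adjoint operator
\[
A=\begin{pmatrix}A^-&B^*\\ B&A^+\end{pmatrix}\qquad\text{on }V^-\oplus V^+,
\]
norm-continuous in $(t,\tau)$. By \eqref{equiv}, $A^\pm$ are even in $\tau$ and $B$ is odd. Each of $A^\pm$ is a compact perturbation of a positive invertible operator, so is Fredholm. By (b) and the compactness of $K$, there is $\delta>0$ with
\begin{equation}\label{below}
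\|A^\pm_{t,0}u\|+|\Pi^\pm_tu|\ge3\delta\|u\|\qquad(t\in K,\ u\in V^\pm).
\end{equation}

Put $\varphi(x)=x/\max(x^2,\delta^2)$ and $\psi(x)=1-x\varphi(x)$. Then $\psi$ is continuous, vanishes outside $[-\delta,\delta]$, and has $\psi(0)=1$. Define
\[
G=\varphi(A^+),\qquad E=\psi(A^+),\qquad S=A^--B^*GB,\qquad F=\psi(S).
\]
These are self-adjoint, norm-continuous, and even in $\tau$. For small $\tau$, the operators $A^+$ and $S$ are within $\delta$ of $A^+_{t,0}$ and $A^-_{t,0}$. By \eqref{below}, $\Pi^+$ and $\Pi^-$ are then injective on the spectral subspaces of $A^+$ and $S$, respectively, for $[-\delta,\delta]$. In particular these subspaces are finite-dimensional, and
\begin{equation}\label{ranges}
\ker(\Pi^+E)=\ker E,\qquad \operatorname{ran}\big(F(\Pi^-)^*\big)=\operatorname{ran}F .
\end{equation}

Let $f_i(t,\tau)$ be the $j$-th min-max value of $S$. It is continuous and even in $\tau$. At $\tau=0$ it has the sign of $\mu_j(t)-\lambda_i(t)$, so $t_if_i<0$ for $|t_i|=1$ and small $\tau$. Let
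\[
c_i(t,\tau)=\begin{pmatrix}\Pi^+E\\ \eta G\end{pmatrix}BF(\Pi^-)^*,
\]
a real matrix of size $(q+n)\times p$, odd in $\tau$. The $k$ matrices $c_i$ have $d$ entries in all. Lemma \ref{BU} gives a point $(t,\tau)$, with $\tau$ on the chosen sphere, where all $f_i$ and $c_i$ vanish.

At this point fix $i$ again. Since $f_i=0$, zero is in the spectrum of $S$, and so is an eigenvalue. Take $u\ne0$ with $Su=0$. Then $u=Fu$, so $c_i=0$ and \eqref{ranges} give $EBu=0$ and $\eta GBu=0$. The function $U=u-GBu$ has odd part $u$, so is non-zero. The odd part of $AU$ is $Su=0$, and its even part is
\[
Bu-A^+GBu=EBu=0 .
\]
Finally $\eta U=0$. Thus $U$ is a cusp form with eigenvalue $\lambda_i(t)$.
\end{proof}

\section{Eigenfunctions on pinched surfaces}

We will verify (a) and (b) on surfaces cut into pairs of pants by very short geodesics. Limits of eigenfunctions under pinching were studied by Wolpert \cite{W1}. We prove the version that we need. For the geometry of pants and collars, see \cite[Chapters 3 and 4]{Bu}.

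\subsection{Constant terms in collars}\label{collars}

Each end of a pair of pants is a geodesic of length $\ell>0$, or a cusp, in which case we put $\ell=0$. When the lengths are at most $1$, the three ends have disjoint neighborhoods
\[
x\in\R/\Z,\quad 1\le y\le\frac{\pi}{2\ell},\qquad
ds^2=\rho^2(dx^2+dy^2),\quad \rho=\frac{\ell}{\sin\ell y},
\]
with $\rho=1/y$ in a cusp. Always $1/y\le\rho\le\pi/2y$. As the lengths go to $0$, the pair of pants converges to the thrice-punctured sphere $P_0=\Gamma(2)\backslash\HH$, smoothly on compact sets and compatibly with these coordinates.

Two ends glued along a geodesic form a collar. Let $z$ be the signed distance from that geodesic, and put
\[
L=\log(2/\ell).
\]
Then $\rho=\ell\cosh z$, and $|z|=L-\log y+o(1)$ for bounded $y$ as $\ell\to0$. If $w$ is the constant term of an eigenfunction in the collar, then $W=\rho^{1/2}w$ satisfies
\begin{equation}\label{ode}
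\frac{d^2W}{dz^2}+\Big(r^2-\frac1{4\cosh^2z}\Big)W=0,
\end{equation}
an equation which does not involve $\ell$. Every complex solution is bounded, and equals $A_\pm e^{-ir|z|}+B_\pm e^{ir|z|}+o(1)$ as $z\to\pm\infty$. Constancy of the Wronskian of $W$ and $\overline W$ gives $|A_+|^2+|A_-|^2=|B_+|^2+|B_-|^2$. Hence the vector of the $A_\pm$ is obtained from that of the $B_\pm$ by a unitary matrix $R$, continuous in $r$. By symmetry, $(1,\pm1)$ are eigenvectors of $R$. Call the eigenvalues $c_\pm$.

Suppose now that $\ell\to0$, that $r$ converges, that $e^{-2irL}\to\omega$, and that the constant terms on the two sides converge to $\alpha_\pm y^s+\beta_\pm y^{1-s}$. Then $\alpha_\pm=\lim e^{-irL}A_\pm$ and $\beta_\pm=\lim e^{irL}B_\pm$, so
\begin{equation}\label{edge}
\alpha=\omega R\beta .
\end{equation}

\subsection{Constant terms on the thrice-punctured sphere}

The Eisenstein series of $P_0$ are regular on $\Re s=\frac12$, and their scattering matrix $\Phi(s)$ is unitary there \cite[Chapter 6]{Iw}. Isometries permute the three cusps arbitrarily, so the diagonal entries of $\Phi$ have a common value $\phi_0$, and the others a common value $\phi_1$. The meromorphic function $\phi_1$ has a pole at $s=1$, so its zeros are discrete.

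Let $u$ be an eigenfunction of polynomial growth on $P_0$, with constant terms $\alpha_jy^s+\beta_jy^{1-s}$ for $j=1,2,3$. Green's formula for $u$ and the three Eisenstein series gives
\begin{equation}\label{vertex}
\beta=\Phi\alpha .
\end{equation}
Suppose that $u$ is odd under the reflection exchanging the first two cusps. Then $\alpha=(\alpha_1,-\alpha_1,0)$, and
\begin{equation}\label{oddvertex}
\beta_1=(\phi_0-\phi_1)\alpha_1,\qquad|\phi_0-\phi_1|=1 .
\end{equation}
So the constant term of $u$ at the first cusp is a multiple of a non-zero real function $w_0(y)$ which depends only on $\lambda$.

\subsection{Limits of eigenfunctions}

Let $X$ be a connected surface glued from pairs of pants along at least one geodesic. A \emph{free eigenfunction} is a solution of $-\Delta u=\lambda u$ on the interiors of the pants, of polynomial growth in the cusps, such that in each collar $u$ minus its constant term extends smoothly across the geodesic. Nothing is required of the constant terms at the geodesics. An eigenfunction of the pseudo-Laplacian becomes a free eigenfunction when its constant terms are continued above $y=a$ by their differential equation.

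Fix $b\ge2$ with $\lambda(\pi/2b)^2\le1$ for the eigenvalues under discussion. Call $u$ \emph{normalized} if $\max|u|=1$ on the union of the pants with their ends cut off at $y=b$.

\begin{prop}\label{limit}
Let $X_\nu$ be glued from pairs of pants in a fixed pattern, with all lengths tending to $0$. Let $u_\nu$ be normalized free eigenfunctions with eigenvalues $\lambda_\nu\to\lambda>\frac14$. Assume that either $\lambda_\nu=\lambda$ for all $\nu$, or $P_0$ has no cusp form of eigenvalue $\lambda$. Then a subsequence converges on each pair of pants, locally with all derivatives, to an eigenfunction of polynomial growth on $P_0$, and the constant terms of these limits are not all zero.
\end{prop}

\begin{rem}
The last assertion reflects the fact that opening a cusp moves every cuspidal eigenvalue of $P_0$. Perturbations of this kind are studied in \cite{W2} and, for cone points, in \cite{Ju}. We use only the sign of the perturbation, so multiplicities do not matter.
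\end{rem}

\begin{proof}
In a collar or cusp, let $u^*$ be $u_\nu$ minus its constant term, and let $H(y)=\int_0^1|u^*|^2dx$. In a collar, continue the coordinate $y$ across the geodesic, up to $\pi/\ell-b$. Beyond height $b$ we have $\lambda_\nu\rho^2\le1$, so $H''\ge(8\pi^2-2)H$. Hence $H\le1$ there: in a collar by convexity, and in a cusp because polynomial growth forces $H$ to decrease. By \eqref{ode}, the constant terms are $O(\sqrt y)$ on each end, uniformly in $\nu$.

Let $P$ be one of the pants of $X_\nu$, and $P'$ the part left after cutting off each geodesic end at $y=\pi/4\ell$. Put $y=1$ away from the ends. Interior elliptic estimates give
\begin{equation}\label{poly}
|u_\nu|+|\nabla u_\nu|\ll y^{2}\qquad\text{on }P',
\end{equation}
and give the convergent subsequence. By the normalization, the limit $f$ on some $P$ is non-zero. It remains to show, when $\lambda_\nu=\lambda$, that $f$ is not a cusp form.

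Attach a flat half-cylinder to each boundary geodesic of $P$, by putting $\rho=\ell$ for $y\ge\pi/2\ell$. The result is conformally a thrice-punctured sphere. Let $\iota$ be the conformal map from it onto $P_0$ respecting the ends, and let $e^{-v}$ be the factor by which $\iota$ multiplies lengths. The function $v$ is locally $C^{1,1}$, and the curvature equation says that
\[
\Delta v=1-e^{-2v}\ \text{ on }P,\qquad \Delta v=-e^{-2v}\ \text{ on the cylinders}.
\]
The Schwarz lemma on the punctured disc $y>1$ gives
\begin{equation}\label{schwarz}
e^{-v}\rho\le\frac1{y-1}.
\end{equation}
So $\liminf v\ge0$ at each puncture. Where $v<0$ it is strictly superharmonic, so $v\ge0$ everywhere. (This inequality is standard for grafted metrics; compare \cite{McM}.)

Thus the maps $\iota$ are $1$-Lipschitz. They keep a base point $p_0\in P$ in a compact part of $P_0$, since loops of bounded length at $p_0$ generate the fundamental group. Any limit of them is a holomorphic self-map of $P_0$ homotopic to the identity, so is the identity. Hence $\iota$ tends to the identity, and $v\to0$, locally uniformly.

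On $P$ we have $0\le\Delta v\le2v$, and $P'$ is at distance more than $\frac12$ from $\partial P$. A point of height $y$ is joined to $p_0$ in $P'$ by a path of length $O(1+\log y)$. Harnack's inequality on the universal cover therefore gives, with $C$ independent of $\nu$,
\begin{equation}\label{harnack}
y^{-C}\,v(p_0)\ll v\ll y^C\,v(p_0)\qquad\text{on }P'.
\end{equation}
At $y=\pi/4\ell$, \eqref{schwarz} gives $e^v\ge\sqrt2\,(\pi/4-\ell)>1.1$ for small $\ell$. Consequently
\begin{equation}\label{vlow}
v(p_0)\gg\ell^{\,C}
\end{equation}
for each boundary length $\ell>0$ of $P$, and there is at least one such length.

Suppose that $f$ is a cusp form, and put $f_\nu=f\circ\iota$. On $P$ it satisfies $-\Delta f_\nu=\lambda e^{-2v}f_\nu$. By \eqref{schwarz}, the circle at a large height $y$ maps to a loop of length at most $1/(y-1)$ around a cusp, so to points of height $\gg y$. Hence $|f_\nu|+|\nabla f_\nu|\ll e^{-cy}$ for some $c>0$. Green's formula on $P'$ and \eqref{poly} give
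\[
\lambda\int_{P'}(1-e^{-2v})\,u_\nu f_\nu\,dA\ \ll\ \sum_{\ell>0}\ell^{-2}e^{-c\pi/4\ell},
\]
the sum being over the geodesic ends of $P$. Divide by $v(p_0)$. By \eqref{vlow}, the right side tends to $0$. By \eqref{harnack}, the weight $(1-e^{-2v})/v(p_0)$ is $O(y^C)$, and is bounded below by a positive constant on each compact set. So the tails of the integral are uniformly small. On compact sets $u_\nu f_\nu\to f^2$. The left side therefore has a positive lower limit, a contradiction.
\end{proof}

\section{Symmetric surfaces and their twists}

\subsection{The surfaces $Y(\ell,\tau)$}

Fix $g\ge2$, $n\ge1$, and $1\le M\le g$. Cut a sphere with $g$ holes and $n$ cusps into pairs of pants, so that two of the holes belong to one pair of pants $P_*$. To each hole attach a \emph{handle}, that is, a pair of pants with two of its ends glued together. The result has type $(g,n)$, and has
\[
D=3g-3+n
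\]
gluing curves $e$. Call the inner curves of $M$ of the handles \emph{active}, and all other curves \emph{passive}. Assign small lengths $\ell_e$, and put $L_e=\log(2/\ell_e)$.

Every pair of pants has a reflection in its seams, the three geodesics joining its ends orthogonally. For the pants of a handle with an active curve, use instead the reflection exchanging the two equal ends, and glue those ends by that reflection. Along passive curves, glue so that the fixed points of the reflections on the two sides match. We obtain an oriented surface $Y(\ell)$ with an orientation-reversing isometric involution $\sigma$. It acts by $x\to-x$ in the cusps and the passive collars, and by $z\to-z$ in the active collars.

Let $\chi$ be smooth, even, supported in $[-1,1]$, and of integral $1$. For $\tau\in\R^D$, define $Y(\ell,\tau)$ by replacing $dx$ with $dx+\tau_e\chi(z)\,dz$ in the metric of the collar of $e$. This twists along $e$ by the fraction $\tau_e$ of a turn, so $(\ell,\tau)$ are Fenchel--Nielsen coordinates. In both kinds of collar, $\sigma$ changes $\tau_e$ to $-\tau_e$. We identify the surfaces for different $\ell$ by diffeomorphisms which depend continuously on $\ell$, commute with $\sigma$, and preserve the cusp coordinates. Any continuous family $\ell(t)$ then gives metrics as in subsection \ref{families}.

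\subsection{Absence of symmetry for $\tau\ne0$}

\begin{prop}\label{asym}
Let $N=84(2g-2+n)$. Suppose that all $\ell_e<1/N$, and that $|L_e-L_{e'}|>\log N$ for $e\ne e'$. If $0<\max|\tau_e|<\frac18$, then $Y(\ell,\tau)$ is asymmetric.
\end{prop}

\begin{proof}
Write $Y(\ell,\tau)=\Gamma\backslash\HH$. In a non-cocompact arithmetic group the traces of squares are integers \cite{Ta}, so each closed geodesic has $2\cosh\ell\ge3$. Thus $\Gamma$ is not arithmetic. By Margulis' theorem that a non-arithmetic lattice has finite index in its commensurator \cite[Chapter IX]{Ma}, the commensurator $\Gamma'$ of $\Gamma$ is discrete. A discrete group of isometries of $\HH$ has covolume at least $\pi/42$, so $[\Gamma':\Gamma]\le N$.

Let $\gamma\in\Gamma$ represent a gluing curve $e$, and let $\gamma'\in\Gamma'$. A power of $\gamma'\gamma\gamma'^{-1}$ with exponent at most $N$ lies in $\Gamma$, and has translation length at most $N\ell_e<1$. By the collar theorem, every closed geodesic of length less than $1$ is a multiple of a gluing curve. So $\gamma'$ takes the axis of $\gamma$ to a lift of a curve $e'$ with $\ell_{e'}\le N\ell_e$. The same argument for $\gamma'^{-1}$ gives $\ell_e\le N\ell_{e'}$. Hence $e'=e$, and $\Gamma'$ permutes the lifts of each gluing curve.

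In particular $\Gamma'$ permutes the lifts of $P_*$, on which $\Gamma$ is transitive. Divide one lift by its orientation-preserving stabilizer in $\Gamma'$. The ends of $P_*$ are three different curves, or two different curves and a cusp, so they stay distinct in the quotient. An orientable orbifold with three ends has Euler characteristic at most $-1$, which is that of $P_*$. So the quotient is $P_*$ itself, and $\Gamma$ is the whole orientation-preserving subgroup of $\Gamma'$.

If $\Gamma'\ne\Gamma$, the surface therefore has an orientation-reversing isometry preserving each gluing curve. On each boundary geodesic of each pair of pants, mark the two feet of the seams and the two points halfway between them. On $Y(\ell)$ the marks from the two sides of $e$ coincide, so on $Y(\ell,\tau)$ they are offset by $\tau_e$ modulo $\frac14$. The isometry takes marks to marks and reverses the sign of the offset. Thus $2\tau_e\in\frac14\Z$ for every $e$, which forces $\tau=0$, contrary to hypothesis.
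\end{proof}

\subsection{Counting odd eigenvalues for $\tau=0$}

\begin{prop}\label{count}
For each $\lambda>\frac14$ there is a real number $\vartheta$, depending only on $\lambda$, and an integer $N_0$, depending also on the gluing pattern, with the following property. Given $\ve>0$, if all $\ell_e$ are small enough, then the number of odd eigenvalues of $Y(\ell)$ which are $<\lambda$, and the number which are $\le\lambda$, both lie between
\[
N_0+\sum_{e\ \mathrm{active}}\Big\lceil\frac{rL_e+\vartheta-\ve}{\pi}\Big\rceil
\qquad\text{and}\qquad
N_0+\sum_{e\ \mathrm{active}}\Big\lceil\frac{rL_e+\vartheta+\ve}{\pi}\Big\rceil .
\]
\end{prop}

\begin{proof}
The two numbers are the index, and the index plus nullity, of $Q$ on $V^-$. Fix $h>1$ with $w_0(h)\ne0$, and put $\kappa=w_0'(h)/w_0(h)$. For odd $u$, let $w_e$ be its constant term on one side of the active curve $e$. Let $\tilde u$ be obtained by removing these constant terms above height $h$, on both sides. Then
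\begin{equation}\label{split}
Q(u,u)=\tilde Q(\tilde u)+2\sum_e\int_h^{\pi/2\ell_e}\big(w_e'^{\,2}-\lambda\rho^2w_e^2\big)\,dy,
\end{equation}
where $\tilde Q$ is computed piecewise. Let $\xi\in\R^M$ list the limits of the constant terms of $\tilde u$ as $y$ increases to $h$. The only conditions on the $w_e$ are $w_e(h)=\xi_e$ and $w_e(\pi/2\ell_e)=0$.

A function $\tilde u$ which is $\tilde Q$-orthogonal to the subspace $\xi=0$ is the truncation of an odd free eigenfunction. Apply Proposition \ref{limit} to any normalized sequence of these, with lengths tending to $0$. By oddness, the limits have zero constant terms except at the active ends. There, by \eqref{oddvertex}, the constant terms are multiples of $w_0$, not all zero. So along a subsequence $\xi$ has a non-zero limit, and the derivatives of the constant terms at $h$ tend to $\kappa$ times that limit.

This has two consequences when all lengths are small. First, $\tilde Q$ is non-degenerate on the subspace $\xi=0$. Its index $N_0$ there is finite and, by continuity, independent of the lengths. Second, the $\tilde Q$-orthogonal complement of that subspace is parametrized by $\xi$, and on it Green's formula gives $\tilde Q=2(\kappa+o(1))|\xi|^2$, uniformly in $\xi$.

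By \eqref{split}, after subtracting $N_0$, our two numbers are bounded above and below by the sums over $e$ of the corresponding numbers for the forms
\[
\int_h^{\pi/2\ell_e}\big(w'^{\,2}-\lambda\rho^2w^2\big)\,dy+(\kappa\mp o(1))\,w(h)^2,
\qquad w(\pi/2\ell_e)=0 .
\]
Each form belongs to equation \eqref{ode}, with a Dirichlet condition at $z=0$ and a Robin condition at $z_e=L_e-\log h+o(1)$. Write the latter as $W'=r\cot\theta_e\cdot W$, where $\theta_e$ tends to a limit $\theta_0\in(0,\pi)$.

Let $W$ be the odd solution of \eqref{ode}, and define its Pr\"ufer angle by $\cot\theta=W'/rW$ and $\theta(0)=0$. Then $\theta'=r-\sin^2\theta/(4r\cosh^2z)$, so $\theta(z)=rz+\theta_\infty+o(1)$. By Sturm's oscillation theorem, the index is the number of integers $j\ge0$ with $\theta_e+j\pi<\theta(z_e)$. Allowing equality adds the nullity. The proposition follows, with $\vartheta=\theta_\infty-\theta_0-r\log h$.
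\end{proof}

\subsection{Detecting eigenfunctions for $\tau=0$}

Fix distinct $\lambda_1,\dots,\lambda_k>\frac14$, with parameters $r_1,\dots,r_k$. Call $T$ an \emph{$\ve$-period} if every $r_iT$ is within $\ve$ of $\pi\Z$. By Dirichlet's approximation theorem there are arbitrarily large $\ve$-periods.

\begin{prop}\label{detect}
There are $L_*\in\R$, a cut-off height $a>1$, and $\ve>0$ with the following property. Suppose that all $\ell_e<\ve$, and that $L_e-L_*$ is an $\ve$-period for every passive $e$. Then an element of the $\lambda_i$-eigenspace of the pseudo-Laplacian of $Y(\ell)$ whose constant terms vanish in the active collars is zero.
\end{prop}

\begin{proof}
Fix $L_*$ and $a$, and suppose that no $\ve$ works. For some $i$ we get a sequence of normalized eigenfunctions to which Proposition \ref{limit} applies. Collect the coefficients of the limiting constant terms, over all ends of all the pants, into vectors $\alpha$ and $\beta$. By \eqref{vertex}, $\beta=\Phi\alpha$, with one block $\Phi$ for each pair of pants. In particular $\alpha\ne0$.

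On the other hand $\alpha=Z\beta$, where $Z$ is block-diagonal with blocks
\[
e^{-2ir_iL_*}R\ \text{ at passive curves},\qquad
-a^{-2ir_i}\ \text{ at cusps},\qquad 0\ \text{ at active curves}.
\]
These come, respectively, from \eqref{edge}, from the vanishing of the constant terms at height $a$, and from the hypothesis. Hence $\det(1-Z\Phi)=0$.

This determinant is a polynomial in $e^{-2ir_iL_*}$ and $a^{-2ir_i}$ with constant term $1$. So it is a real-analytic function of $(L_*,a)$ which is not identically zero. It suffices to choose $(L_*,a)$ off the zero sets of these $k$ functions.
\end{proof}

In an active collar, the constant term of an odd or even eigenfunction is a multiple of the odd or even solution of its differential equation. Let $\Pi^\mp u$ list the integrals of $u$ against that solution over the regions $|z|\le1$ of the $M$ active collars. On the surfaces of Proposition \ref{detect}, these maps satisfy hypothesis (b) of Theorem \ref{break}, with $p=q=M$.

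\section{Cusp forms on asymmetric surfaces}

\subsection{Prescribed eigenvalues}

Keep $\lambda_1,\dots,\lambda_k$ as above, with $\vartheta_i$ from Proposition \ref{count}. Call $L$ \emph{regular} if no $r_iL+\vartheta_i$ lies in $\pi\Z$. Let $\mathbf n(L)\in\Z^k$ have components $n_i(L)=\lceil(r_iL+\vartheta_i)/\pi\rceil$. The next lemma is a form of the Mirsky--Newman argument for systems of arithmetic progressions.

\begin{lem}\label{span}
The differences $\mathbf n(L')-\mathbf n(L)$, for regular $L$ and $L'$, span $\R^k$.
\end{lem}

\begin{proof}
Otherwise a non-trivial combination $\sum b_in_i$ is constant almost everywhere. Each $n_i$ is a linear function plus a sawtooth of period $\pi/r_i$. The linear parts must cancel, so the combination of sawtooth functions is constant. Take the smallest $r_i$ with $b_i\ne0$. The frequency $2r_i$ occurs in the $i$-th sawtooth, and in no other one present in the combination. This is a contradiction.
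\end{proof}

\begin{thm}\label{main}
Let $\lambda_1,\dots,\lambda_k>\frac14$ be distinct. There is an integer $M\ge1$, depending only on these numbers and equal to $1$ when $k=1$, such that the following holds whenever $n\ge1$ and
\begin{equation}\label{room}
kM(M+n)<3g-3+n .
\end{equation}
There are uncountably many non-isometric asymmetric hyperbolic surfaces of genus $g$ with $n$ cusps, each having cusp forms with all the eigenvalues $\lambda_1,\dots,\lambda_k$.
\end{thm}

\begin{rem}
For $k=1$, condition \eqref{room} says exactly that $g\ge2$. For any fixed $n$ and $\lambda_1,\dots,\lambda_k$, it holds for all large $g$.
\end{rem}

\begin{proof}
We first choose $M$ and continuous functions $\tilde L_e(t)$ on $K$, one for each active curve. For $k=1$, take $M=1$, and let $\tilde L(t)$ move linearly between regular values with $n_1(\tilde L(1))>n_1(\tilde L(-1))$.

For $k>1$, Lemma \ref{span} gives regular $L^{0},\dots,L^{k}$ such that the matrix $J$ with columns $\mathbf n(L^{c})-\mathbf n(L^{0})$ is invertible. Take $M=km$, with $m$ to be chosen. Index the active curves by $(c,j)$, with $1\le c\le k$ and $1\le j\le m$. For $x\in[0,m]^k$ put
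\[
\tilde L_{c,j}=L^{0}+\min\big(1,\max(0,x_c-j+1)\big)\,(L^{c}-L^{0}).
\]
As $x_c$ increases, the curves $(c,j)$ move from $L^0$ to $L^c$ one after another. At most $k$ curves are in motion at any $x$, and the others are at regular values. So for small $\ve$, and any $\ve_e$ with $|\ve_e|\le2\ve$,
\begin{equation}\label{linear}
\Big|\sum_e\Big\lceil\frac{r_i\tilde L_e+\vartheta_i+\ve_e}{\pi}\Big\rceil-Mn_i(L^0)-(Jx)_i\Big|\le C_0,
\end{equation}
with $C_0$ independent of $m$. Let $x_0$ be the center of $[0,m]^k$, and put
\[
x=x_0+(C_0+1)J^{-1}t\qquad(t\in K).
\]
Fix $m$ so large that these points lie in $[0,m]^k$. Every value of the sum in \eqref{linear} on the face $t_i=1$ then exceeds every value on the face $t_i=-1$. The same holds for our choice when $k=1$.

Now let $(g,n)$ satisfy \eqref{room}. This implies $g\ge\max(2,M)$, so the surfaces $Y(\ell,\tau)$ are defined. Take $L_*$ and $a$ from Proposition \ref{detect}, and take $\ve$ small. Put
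\[
L_e(t)=\tilde L_e(t)+T_e\ \text{ for active }e,\qquad L_e=L_*+T_e\ \text{ for passive }e,
\]
where the $T_e$ are $\ve$-periods. Choose them so large, and so far apart, that Propositions \ref{asym}, \ref{count} and \ref{detect} apply for all $t\in K$.

Up to an integer independent of $t$, the two bounds in Proposition \ref{count} are sums of the kind in \eqref{linear}. So there is an index $j$ such that $Y(\ell(t))$ has at least $j$ odd eigenvalues $<\lambda_i$ when $t_i=1$, and fewer than $j$ odd eigenvalues $\le\lambda_i$ when $t_i=-1$. This is hypothesis (a) of Theorem \ref{break}, for the constant functions $\lambda_i$. Hypothesis (b) holds with $p=q=M$, and \eqref{room} says that $d<D$.

Theorem \ref{break} gives surfaces $Y(\ell(t),\tau)$ with the required cusp forms, for every small positive value of $|\tau|$. They are asymmetric by Proposition \ref{asym}. An isometry class accounts for only countably many points of Teichm\"uller space, so uncountably many classes occur.
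\end{proof}

\subsection{Dimension of the set of examples}

If the eigenvalues are prescribed only approximately, each cusp form costs just $n$ parameters.

\begin{thm}\label{dim}
Let $k,n\ge1$ and $kn<3g-3+n$. Let $I_1,\dots,I_k$ be disjoint non-empty open intervals in $(\frac14,\infty)$. In the Teichm\"uller space of type $(g,n)$, the asymmetric surfaces having a cuspidal eigenvalue in every $I_i$ form a set of Hausdorff dimension at least $6g-6+2n-kn$.
\end{thm}

\begin{proof}
The hypothesis implies $g\ge2$. Take $M=1$. Choose $\lambda_i\in I_i$ at which $P_0$ has no cusp form and $\phi_1\ne0$. Since $\Phi$ is unitary and takes $(1,1,0)$ to $(\phi_0+\phi_1,\phi_0+\phi_1,2\phi_1)$, we have $|\phi_0+\phi_1|<1$. For each $i$, define $\omega$, of modulus $1$, by
\begin{equation}\label{omega}
\omega\,c_-(\phi_0-\phi_1)=1 .
\end{equation}
In the matrix $Z$ from the proof of Proposition \ref{detect}, replace the active block by $\omega c_+$ times the orthogonal projection onto the line through $(1,1)$. The polynomial $\det(1-Z\Phi)$ now has constant term $1-\omega c_+(\phi_0+\phi_1)\ne0$. Choose $L_*$ and $a$ so that the determinant is non-zero for every $i$.

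Take a sequence $Y(\ell^\nu)$ with all lengths tending to $0$, satisfying the conditions on lengths in Proposition \ref{asym}. Require that $L_e-L_*$ be a $(1/\nu)$-period for each passive $e$. Require also that the value $L$ for the active curve be so large that $L_e/L\to0$ for each passive $e$.

Multiply the odd solution of \eqref{ode} by $\chi(2z/L)$. This gives an odd function $u$, supported in the active collar, with $\|(\Delta+\lambda_i)u\|\ll\|u\|/L$. Hence $Y(\ell^\nu)$ has an odd eigenvalue $\lambda_{i,\nu}=\lambda_i+O(1/L)$. In particular $r_{i,\nu}L_e=r_iL_e+o(1)$ for passive $e$.

We apply Proposition \ref{limit} at these eigenvalues three times. First, for large $\nu$, a non-zero odd eigenfunction cannot have zero constant term in the active collar. So the odd eigenspace is a line. Second, the limit of normalized odd eigenfunctions has $\alpha_1\ne0$, so \eqref{edge}, \eqref{oddvertex} and \eqref{omega} show that $e^{-2ir_{i,\nu}L}\to\omega$. Third, a sequence of even eigenfunctions of the pseudo-Laplacian would then give a non-zero solution of $\alpha=Z\Phi\alpha$. So for large $\nu$ the even eigenspace is zero.

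Fix a large $\nu$ and a small $\delta>0$. Keep the lengths $\ell=\ell^\nu$ independent of $t$, and put $\lambda_i(t)=\lambda_{i,\nu}+\delta t_i\in I_i$. Hypotheses (a) and (b) of Theorem \ref{break} hold with $p=1$ and $q=0$, so $d=kn<D$. Since (a) is a strict inequality and (b) is equivalent to \eqref{below}, both continue to hold for all $\ell$ in a neighborhood of $\ell^\nu$.

For each such $\ell$ and each small radius, the twists giving the required cusp forms meet every great $d$-sphere in the sphere of that radius in $\R^D$. A ball of radius $\epsilon$ meets a proportion $O(\epsilon^{D-1-d})$ of these great spheres. So this set of twists has positive Hausdorff measure in dimension $D-1-d$. The corresponding surfaces are asymmetric by Proposition \ref{asym}.

Finally, by Eilenberg's inequality \cite[2.10.25]{Fe}, a set of measure zero in dimension $2D-d$ meets almost every fiber of the map $(\ell,\tau)\to(\ell,|\tau|)\in\R^{D+1}$ in a set of measure zero in dimension $D-1-d$. So our set has positive measure in dimension $2D-d=6g-6+2n-kn$.
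\end{proof}

\begin{cor}
For every $g\ge2$, some asymmetric surface of genus $g$ with one cusp has at least $3g-3$ distinct embedded eigenvalues.
\end{cor}

\begin{proof}
Take $n=1$ and $k=3g-3$ in Theorem \ref{dim}.
\end{proof}

\subsection{Remarks on what is not proved}

Theorem \ref{main} places the given numbers in the cuspidal spectrum. It does not say that they exhaust it. Nor can the construction be repeated to give infinitely many cusp forms on one surface, since each form uses at least $n$ of the $3g-3+n$ twists. The same count is why the argument gives nothing in genus $0$ or $1$.

Our surfaces have no symmetry, but they lie close to surfaces which do. We do not know whether surfaces with cusp forms are dense in Teichm\"uller space. The stronger suggestion of \cite{FL}, that \emph{every} cusp form on a surface with one cusp persists along a hypersurface, is also not proved here.

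\end{document}
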